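\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\tB}{\widetilde B}
\newcommand{\sv}{\mathsf v}
\newcommand{\se}{\mathsf e}
\newcommand{\bS}{\mathbf S}
\newcommand{\ep}{\epsilon}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
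\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title{A prime geodesic theorem for strata and orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM$ be a component of a stratum of quadratic differentials, or any affine invariant submanifold, of dimension $h$ and rank $r$. We show that the Ruelle zeta function of the Teichm\"uller flow on $\cM$ is meromorphic in $\RE s>h-1$. Its zeros and poles there are real, and they come from small eigenvalues of a foliated Laplacian. It follows that the number of closed geodesics of length at most $R$ is $\Li(e^{hR})$ plus finitely many secondary terms, with error $O(e^{(h-\frac1{2r}+\delta)R})$. For smoothed counts the error is $O(e^{(h-1+\delta)R})$.
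\end{abstract}

\maketitle

\section{Introduction}

The Teichm\"uller flow $g_t$ acts on every stratum of unit area abelian or quadratic differentials, and its periodic orbits are the axes of pseudo-Anosov maps. Let $\cM$ be a connected component of such a stratum or, more generally, the unit area locus of an affine invariant submanifold (see \S\ref{Sec:Period}). Let $h=\frac12(1+\dim_\R\cM)$ and let $r$ be the rank of $\cM$. We have $2r\le h$, and $r=g$ for a stratum of abelian differentials in genus $g$. A \emph{closed geodesic} is a periodic orbit $\gamma$ of $g_t$ in $\cM$, and its length $\ell(\gamma)$ is its least period. Let $N(\cM,R)$ be the number of closed geodesics of length at most $R$.

For strata, Eskin, Mirzakhani and Rafi \cite{EMR} proved that $N(\cM,R)\sim e^{hR}/hR$. In this paper we prove, for every $\cM$, the analogue of the Huber--Selberg theorem for hyperbolic surfaces, with its secondary terms and a power saving error.

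Let $\cM^{(d)}$ be the space of surfaces in $\cM$ with $d$ additional ordered marked points. The hyperbolic Laplacians on the $\SL$--orbits fit together into a foliated Laplacian on $\mathrm{SO}(2)\backslash\cM^{(d)}$. By Avila and Gou\"ezel \cite{AG}, its spectrum below $1/4$ is discrete. Let $0=\lambda_0<\lambda_1<\cdots$ be the distinct eigenvalues below $1/4$ for $d=4r$, and put
$$
s_j=h-1+\sqrt{1-4\lambda_j}.
$$
Thus $h=s_0>s_1>\dots>h-1$, and the $s_j$ can accumulate only at $h-1$.

\begin{theorem}\label{Thm:main}
There are integers $m_j$, with $m_0=1$, such that for every $\delta>0$,
$$
N(\cM,R)=\sum_{s_j>h-\frac1{2r}}m_j\Li\big(e^{s_jR}\big)+O\Big(e^{(h-\frac1{2r}+\delta)R}\Big).
$$
In particular, $N(\cM,R)=\Li(e^{hR})+O(e^{(h-\kappa)R})$ for some $\kappa>0$.
\end{theorem}

Here $\Li(x)=\int_2^x dt/\log t$. A formula for $m_j$ is given in \eqref{Eq:mj}. For a Teichm\"uller curve we have $h=2$ and $r=1$, and with $x=e^{2R}$ the error is the classical $O(x^{3/4+\delta})$.

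\subsection*{The zeta function}
Theorem \ref{Thm:main} follows from a statement about the product
$$
\zeta(s)=\prod_\gamma\big(1-e^{-s\ell(\gamma)}\big)^{-1},\qquad \RE s>h.
$$

\begin{theorem}\label{Thm:zeta}
The function $\zeta$ extends meromorphically to $\RE s>h-1$. It has order $-m_j$ at $s_j$, and it has no other zeros or poles in this half-plane. For every $\delta>0$,
$$
\zeta'(s)/\zeta(s)=O\big(|\IM s|^{2r-1}\big)\qquad\text{when }\RE s\ge h-1+\delta,\ |\IM s|\ge1.
$$
\end{theorem}

With a smooth cutoff, the whole half-plane is visible in the count.

\begin{theorem}\label{Thm:smooth}
For every $\varphi\in C_c^\infty(\R)$ and $\delta>0$,
$$
\sum_\gamma\ell(\gamma)\,\varphi(\ell(\gamma)-R)=\sum_{s_j>h-1+\delta}m_j\int\varphi(t-R)e^{s_jt}\,dt+O\big(e^{(h-1+\delta)R}\big).
$$
\end{theorem}

\subsection*{Geodesics near infinity}
Along the way we extend \cite[Theorem 1.1]{EMR} to all orbit closures.

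\begin{theorem}\label{Thm:thin}
For every $\delta>0$ there is a compact set $K\subset\cM$ with the following property. For $0\le\theta\le1$, the number of closed geodesics of length at most $R$ that spend a proportion at least $\theta$ of their time outside $K$ is $O(e^{(h-\theta+\delta)R})$.
\end{theorem}

\subsection{Notes on the proof}
\subsubsection*{1}
We compute, in two ways, the trace of the flow composed with a smoothing operator. The flow is linear in period coordinates, so the contribution of a closed geodesic can be found by an explicit change of variables (\S\ref{Sec:Geometric}).

\subsubsection*{2}
A closed geodesic of length $R$ can reach systole $e^{-CR}$, so the estimates must be uniform far into the thin part. We work in balls of fixed radius for the Avila--Gou\"ezel--Yoccoz norm. The relevant part of $\cM$ is covered by polynomially many (in $R$) such balls (\S\ref{Sec:Cover}). This uses Filip's algebraicity theorem, and it takes the place of the intersection estimates for triangulations in \cite{EMR}.

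\subsubsection*{3}
The trace weights each closed geodesic by the inverse of a determinant. To remove the weight we twist by tensor powers of the Hodge bundle, and the twisted representations of $\SL$ are not unitary. The main observation (\S\ref{Sec:Hodge}) is that, after the natural normalization, a correlation twisted $d$ times is an ordinary correlation on $\cM^{(d)}$ up to $O(e^{-2t})$. This is why marked points appear, and why the zeros and poles are real.

\subsection{Further remarks and references}
\subsubsection*{1}
The first bounds for $N(\cM,R)$ are due to Veech \cite{Ve}. The asymptotic formula was proved for the whole moduli space by Eskin and Mirzakhani \cite{EM1} and for strata in \cite{EMR}; see also Hamenst\"adt \cite{H1}. Wright \cite[Problem 14.3]{Wr} asked for it in orbit closures, and Rached \cite{Rac} bounded the number of thin closed geodesics in rank one. Power savings are known for related problems, such as counting simple closed curves \cite{EMM2} and lattice points \cite{Ara}. We know of no earlier error term for $N(\cM,R)$ outside the homogeneous cases.

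\subsubsection*{2}
Avila and Gou\"ezel \cite[\S1]{AG} proposed continuing $\zeta$, and predicted correction terms coming from small eigenvalues. Theorems \ref{Thm:main} and \ref{Thm:zeta} confirm this, with the eigenvalues taken on $\cM^{(4r)}$.

\subsubsection*{3}
The half-plane in Theorem \ref{Thm:zeta} cannot be enlarged in general, since for the modular surface $\zeta$ has infinitely many non-real poles on $\RE s=h-1$ (see \cite{Iw}). One would like the error $O(e^{(h-1+\delta)R})$ for the sharp count as well. We do not prove this. For the modular surface it is a well-known open conjecture; see \cite{AR} for recent progress. We also do not decide whether $m_j\neq0$ for some $j\ge1$ when $\cM$ is a stratum.

\subsubsection*{4}
Several ideas are borrowed. The use of a Margulis function, and the cancellation of local multiplicities in the thin part, come from \cite{EM1,EMR}. Expanding the determinant in exterior powers goes back to Ruelle; see \cite{GLP}. Identity \eqref{Eq:Casimir} is a form of Ratner's differential equation \cite{Rat}; compare \cite{DFG}. Wave packets of width $|\xi|^{-1/2}$ are used by Faure and Tsujii \cite{FT}. The use of marked points was suggested by the theorem of Faure, Gou\"ezel and Lanneau \cite{FGL}, which reads the resonances of a single pseudo-Anosov map from its action on cohomology.

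\subsection{Choosing constants}\label{Sec:Constants}
We first fix a small radius $\rho>0$ depending only on the topology. Next we fix a small $\delta>0$ with $h-1+\delta\ne s_j$ for all $j$. This determines a compact set $K$ (Proposition \ref{Prop:returns}) and then a time $T$ (Lemma \ref{Lem:hyp}). Finally, $\eta=\delta/(10h)$ and $L$ is an integer with $L\ge6/\eta$. The length $R$ is large compared to all of these.

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constant $C$ may depend on $\cM$, on the choices above, and on bounds for finitely many derivatives of test functions. It never depends on $R$, on the frequency $\xi$, or on a base point. In the expressions $O(\rho)$ and $C\rho$ the constant depends only on the topology. We put $\jx=1+|\xi|$.

\section{Translation surfaces and affine invariant submanifolds}

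\subsection{Period coordinates}\label{Sec:Period}
Fix a closed oriented surface $S$ of genus at least one, a finite non-empty set $\Sigma\subset S$, and cone angles at $\Sigma$. The angle $2\pi$ is allowed. Let $\tH$ be the corresponding space of marked translation surfaces, $\MCG$ the mapping class group acting on it, and $\cT$ the Teichm\"uller space of $(S,\Sigma)$.

The period map $x\mapsto a_x+ib_x\in H^1(S,\Sigma;\C)$ is a local homeomorphism. So two continuous maps from a connected space to $\tH$ coincide if they have the same periods and agree at one point. We call this \emph{unique lifting}. Let $p\colon H^1(S,\Sigma)\to H^1(S)$ be the natural map, and let $\langle v,w\rangle$ be the intersection number of $pv$ and $pw$. Then
$$
\area(x)=\langle a_x,b_x\rangle,\qquad g_t(a,b)=(e^ta,e^{-t}b),\qquad u_s(a,b)=(a+sb,b).
$$
Put $\sigma(x)=\frac12\log\area(x)$. We write $x(\beta)$ for the period of a saddle connection $\beta$, and $\sys(x)$ for the length of the shortest saddle connection after rescaling $x$ to area one.

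By \cite{EM2,EMM1}, each $\mathrm{GL}_2^+(\R)$--orbit closure is the image of a connected component $\cN$ of the set of $x\in\tH$ with periods in $V_\C=V\oplus iV$. Here $V\subset H^1(S,\Sigma;\R)$ is a subspace, of dimension $h$. The space $H=p(V)$ is symplectic \cite{AEM}, and its dimension is $2r$. Put $V_{\rm rel}=V\cap\ker p$, and let $\cN_1\subset\cN$ be the unit area locus.

Let $\Gamma_0$ be the torsion-free group of mapping classes that preserve $\cN$, fix $\Sigma$ pointwise and act trivially on $H_1(S;\Z/3)$. Let $\Gamma\subset\MCG\times\{\pm1\}$ be any group that preserves $\cN$ and contains $\Gamma_0$, where $-1$ acts by $x\mapsto-x$. We prove the theorems for
$$
\cM=\Gamma\backslash\cN_1.
$$
This covers the following cases.
\begin{itemize}
\item If $\Gamma$ is the stabilizer of $\cN$ in $\MCG$, then $\cM$ is the normalization of the orbit closure. The self-crossing locus is a finite union of smaller orbit closures, so it does not affect Theorems \ref{Thm:main} and \ref{Thm:smooth}.
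\item For a stratum of squares of abelian differentials, include $-1$ in $\Gamma$.
\item For any other stratum of quadratic differentials, pass to the orientation double cover, with involution $\iota$. Take $V$ to be the anti-invariant subspace and $\Gamma$ the group of lifts. It contains $\Gamma_0$: for $\phi\in\Gamma_0$ the commutator $[\phi,\iota]\in\Gamma_0$ fixes $\cN$ pointwise, and so is trivial.
\end{itemize}

Elements of $\Gamma$ are symplectic on $H$ and have finite order on $V_{\rm rel}$, so they preserve Lebesgue measure on $V$. Lebesgue measure on $\cN$ is $dx=e^{2h\sigma}d\sigma\,d\mu$, where $\mu$ is an $\SL$--invariant measure on $\cN_1$. It descends to $\cM$ by the rule $\int_\cM\sum_{\phi\in\Gamma}f\circ\phi\,d\mu=\int_{\cN_1}f\,d\mu$. The result is finite and ergodic, and we scale $dx$ so that $\mu(\cM)=1$.

\subsection{The Avila--Gou\"ezel--Yoccoz norm}
For $v\in H^1(S,\Sigma;\C)$ put
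$$
\|v\|_x=\sup_\beta|v(\beta)|/|x(\beta)|,
$$
where $\beta$ runs over the saddle connections of $x$. The associated Finsler metric is complete, the logarithm of the systole is Lipschitz, and along a path of length $l$ the norm of a fixed class changes by a factor at most $e^l$; see \cite[\S2.2]{AGY} and \cite[\S5]{AG}. Hence, if $\|v\|_x<1$, the straight path in the direction $v$ lifts to a path from $x$ to a point $x+v\in\tH$, and
$$
1-\|v\|_x\le\|w\|_{x+v}/\|w\|_x\le(1-\|v\|_x)^{-1}.
$$
Put $\tB(x,c)=\{x+v:\|v\|_x<c\}$. For $x\in\cN$ put $B(x,c)=\tB(x,c)\cap\cN$, which is the set of such points with $v\in V_\C$. Let
$$
\sv(x)=\vol B(x,1/10),\qquad \nu(x)=\#\{\phi\in\Gamma:\phi x\in B(x,\rho/4)\}.
$$
We use four properties.

\smallskip\noindent\textbf{(P1)}
On $\tB(x,1/2)$ the Teichm\"uller distance to $x$ is bounded, since holomorphic maps to $\cT$ decrease the Kobayashi distance (Royden). So Hodge norms on this ball are comparable. The same holds for the norms $\|\cdot\|_y$ and for systoles.

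\smallskip\noindent\textbf{(P2)}
We have $\|a_x\|_x,\|b_x\|_x\le1$, and $|\langle v,w\rangle|\le9\area(x)\|v\|_x\|w\|_x$ for real $v,w$. Indeed, if $v$ and $w$ have norm $1/3$, the four areas $\langle a_x\pm v,b_x\pm w\rangle$ are positive and add up to $4\area(x)$, and $4\langle v,w\rangle$ is a signed sum of them.

\smallskip\noindent\textbf{(P3)}
For real $v$, the function $\|e^{-t}v\|_{g_tx}$ is non-increasing in $t$, and $\|e^tv\|_{g_tx}$ is non-decreasing. This is immediate from the definition.

\smallskip\noindent\textbf{(P4)}
For all $x,y\in\cN$, at most $O(\nu(x))$ elements $\phi\in\Gamma$ have $\phi y\in B(x,1/10)$. Moreover $\nu(y)\asymp\nu(x)$ for $y\in B(x,1/10)$.

To see this, cut $B(x,1/2)$ into boundedly many sets of $\|\cdot\|_x$--diameter less than $\rho/8$. If $\phi y$ and $\phi'y$ lie in the same set, then $\phi^{-1}\phi'$ is counted by $\nu(y)$. So $\#\{\phi:\phi y\in B(x,1/2)\}\lesssim\nu(y)$. If $y\in B(x,1/9)$, an element counted by $\nu(y)$ keeps $x$ in $B(x,1/2)$, so $\nu(y)\lesssim\nu(x)$. Both claims follow.

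Since $\mu$ is finite, (P4) also gives $\sv(x)\lesssim\nu(x)$ for $x\in\cN_1$.

\subsection{Hyperbolicity}
The next lemma is known; compare \cite[\S4]{AG} and \cite[\S7]{EMR}.

\begin{lemma}\label{Lem:hyp}
For every compact $K\subset\cM$ there is $T$ with the following property. If the segment from $x$ to $g_tx$ spends time at least $T$ over $K$, then for $v\in V$,
$$
\|e^{-t}v\|_{g_tx}\le\rho\|v\|_x\ \text{ if }\langle a_x,v\rangle=0,\qquad
\|e^{-t}v\|_{x}\le\rho\|v\|_{g_tx}\ \text{ if }\langle v,b_x\rangle=0.
$$
\end{lemma}

\begin{proof}
By (P3) we may assume that both endpoints lie over $K$. Choose $s$ with $g_sx$ over $K$ and with time at least $T/2$ spent over $K$ on each side of $s$. If $\langle a_x,v\rangle=0$, then $pv$ is a multiple of $pa_x$ plus a class orthogonal to $a_x$ and $b_x$. By Forni \cite[\S2]{Fo}, the logarithmic derivative of the Hodge norm of such a class is at most $1$ everywhere, and at most $1-c$ over $K$, where $c=c(K)>0$. Hence $e^{-s}v=v_1+v_2$ with
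$$
\|v_1\|_{g_sx}\lesssim e^{-cT/2}\|v\|_x,\qquad v_2\in\ker p,\qquad \|v_2\|_{g_sx}\lesssim\|v\|_x.
$$
Over $K$, the norm on $\ker p$ is comparable to a fixed $\MCG$--invariant norm. Using (P3) for $v_1$, we get $\|e^{-t}v\|_{g_tx}\lesssim(e^{-cT/2}+e^{-T/2})\|v\|_x$, with constants depending only on $K$. This proves the first inequality. The second is symmetric.
\end{proof}

\subsection{Closed geodesics}
For $\phi\in\Gamma$, let $\Ax(\phi)$ be the set of $x\in\cN$ such that $\phi x=g_\ell x$ for some $\ell>0$. If it is non-empty, then $\phi$ is pseudo-Anosov and $\ell=\ell_\phi$ depends only on $\phi$. By uniqueness of the invariant foliations, $\Ax(\phi)$ then consists of at most two surfaces $\{\pm e^\sigma g_tx\}$. We give it the measure $d\sigma\,dt$.

\begin{lemma}\label{Lem:depth}
On a closed geodesic of length $\ell$ we have $\sys\gtrsim e^{-C\ell}$.
\end{lemma}

\begin{proof}
Let $\beta$ be a shortest saddle connection at a point of the geodesic, and let $\phi$ be the associated affine map. The subsurfaces filled by $\beta,\phi\beta,\dots,\phi^j\beta$ increase with $j$. If two consecutive ones agree, they are $\phi$--invariant and hence equal to $S$. So for some bounded $j$ these arcs cut $S$ into discs. Their total length is $O(e^{j\ell}\sys)$. The discs have non-positive curvature, so the isoperimetric inequality gives $1\lesssim(e^{j\ell}\sys)^2$.
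\end{proof}

\section{Covering the thin part}\label{Sec:Cover}

In this section $D\ge2$, and a surface is \emph{$D$--thick} if it has area one and $\sys\ge e^{-D}$.

\begin{proposition}\label{Prop:cover}
The $D$--thick part of $\cN_1$ is covered by the $\Gamma$--translates of at most $D^C$ balls $B(x_i,\rho/4)$ with $x_i\in\cN_1$.
\end{proposition}

\subsection{Balls in the stratum}
Put $n=\dim H_1(S,\Sigma;\R)$.

\begin{lemma}\label{Lem:basis}
A Delaunay triangulation of $x\in\tH$ has edges $\beta_1,\dots,\beta_n$ that form a basis of $H_1(S,\Sigma;\R)$ and satisfy $\|v\|_x\lesssim\max_j|v(\beta_j)|/|x(\beta_j)|$ for all $v$.
\end{lemma}

\begin{proof}
Give $H_1(S,\Sigma;\R)$ the norm $|c|=\inf\sum|t_\beta|\,|x(\beta)|$, where the infimum is over finite expressions $c=\sum t_\beta\beta$ in saddle connections. Let $\mathcal B$ be its unit ball, and let $\mu_1\le\dots\le\mu_n$ be the successive minima of the integer lattice.

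First, an integer class $c$ is a sum of saddle connections of length at most $2|c|$. Indeed, take a real cycle of length at most $2|c|$ representing $c$. Write it as $c_0+\partial f$, where $c_0$ is an integer cycle and $f$ is a piecewise constant function. The integer cycles $c_0+\partial\lfloor f+s\rfloor$, for $0\le s\le1$, have the same average length as the real cycle. Pull a shortest one tight.

Second, every saddle connection $\beta$ is a sum of Delaunay edges that are no longer than $\beta$. If $\beta$ is not itself an edge, then its midpoint is joined to $\Sigma$ by a segment of length at most $|x(\beta)|/2$ other than the two halves of $\beta$. So $\beta$ is the sum of two paths, each with a corner and of length at most $|x(\beta)|$. Pulling them tight gives strictly shorter saddle connections, and we conclude by induction on length.

Hence there are independent Delaunay edges with $|x(\beta_j)|\le2\mu_j$. The convex hull of the points $\pm\beta_j/|x(\beta_j)|$ lies in $\mathcal B$. By Minkowski's second theorem, its volume is at least $\vol(\mathcal B)/(2^nn!)$. So every point of $\mathcal B$ has bounded coordinates in the basis $\beta_j/|x(\beta_j)|$. Apply this to the points $\beta/|x(\beta)|$.
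\end{proof}

\begin{lemma}\label{Lem:ambient}
Fix $c>0$ small and $C_0>0$.
\begin{enumerate}
\item The $D$--thick part of $\tH$ is covered by the $\MCG$--translates of $O(D^n)$ balls $\tB(y,c)$ with $D$--thick centers.
\item The $D$--thick points of $\tH$ that lie over a given subset of $\cT$ of diameter at most $C_0$ are covered by $D^C$ balls $\tB(y,10c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A $D$--thick surface has diameter $O(e^D)$, so its Delaunay edges have length between $e^{-D}$ and $O(e^D)$. Up to $\MCG$ there are finitely many choices of a triangulation and of edges $\beta_j$. Fix one. Cut the range of $(\log x(\beta_j))_j$ in $(\C/2\pi i\Z)^n$ into $O(D^n)$ small cubes. In each cube, the periods for which all triangles are positively oriented form a semialgebraic set of bounded complexity. It has boundedly many components, and each component parametrizes a connected family of surfaces. Suppose the family contains a $D$--thick $y$ for which these edges are the ones given by Lemma \ref{Lem:basis}. Then it lies in $\tB(y,c)$, by that lemma and unique lifting.

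(2) By (1) and (P1), it is enough to consider one center $y$, with underlying Riemann surface $X$, and to cover the balls $\tB(\phi y,c)$ for
$$
\phi\in I(C_1)=\{\phi\in\MCG:d_\cT(X,\phi X)\le C_1\}.
$$
Here $C_1=C_0+O(1)$. Let $\alpha$ run over the short curves of $X$, and let $F_\alpha$ be the maximal flat cylinder of $\alpha$, possibly degenerate. We use two standard estimates, recorded in \cite[Lemma 2.3 and \S3.2]{EMR}. The first is $|I(C_1+1)|\lesssim\prod_\alpha\Ext_X(\alpha)^{-1}$. The second says that $\Ext_X(\alpha)^{-1}$ is comparable to $\Mod F_\alpha$ plus the moduli of two expanding annuli, and that these are $O(1+\log^+(\text{width}/\text{flat length of }\alpha))$. Together they give
$$
|I(C_1+1)|\lesssim\prod_\alpha(\Mod F_\alpha+D).
$$

Shearing $F_\alpha$ is a path of speed at most one, and the shear by $1/\Mod F_\alpha$ is the Dehn twist about $\alpha$. So there is a set $\mathcal W$ of multitwists with $\mathcal Wy\subset\tB(y,c)$ and $|\mathcal W|\gtrsim\prod_\alpha(1+\Mod F_\alpha)$. Take a maximal family of $\phi\in I(C_1)$ for which the sets $\phi\mathcal W\subset I(C_1+1)$ are disjoint. It has at most $D^C$ members. For any $\phi'\in I(C_1)$, the set $\phi'\mathcal W$ meets one of these sets $\phi\mathcal W$, and then $\tB(\phi'y,c)\subset\tB(\phi y,10c)$.
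\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:cover}]
By Filip \cite{Fi}, orbit closures are algebraic. So the complex manifold $P=\Gamma_0\backslash\cN/\C^*$ is quasi-projective, and it maps properly to the moduli space of pointed curves. Choose a normal crossing compactification of $P$ that maps to the Deligne--Mumford compactification. Then $P$ is covered by finitely many charts $(\mathbb D^*)^k\times\mathbb D^{h-1-k}$, and we may assume that the parts where all $|z_j|\le1/2$ still cover.

For $j\le k$ the divisor $z_j=0$ maps to the boundary. So some node has plumbing parameter $O(|z_j|^{c})$, with $c>0$. For small $z_j$ the surface then contains an essential annulus of modulus $\gtrsim\log(1/|z_j|)$, which gives $\sys^2\lesssim1/\log(1/|z_j|)$. Thus on the $D$--thick part, $\log\log(1/|z_j|)\le2D+O(1)$.

Cut the range of each $\log\log(1/|z_j|)$ into unit intervals, and let $\arg z_j$ run over $[0,2\pi]$. We get $O(D^k)$ sets, each of bounded hyperbolic diameter in the universal cover of the chart. By Royden's theorem, each lifts to a subset of $\cN/\C^*$ whose image in $\cT$ has bounded diameter. Apply Lemma \ref{Lem:ambient}(2) with $c=\rho/200$. If one of the resulting balls contains a point $x_i\in\cN_1$, then its intersection with $\cN$ lies in $B(x_i,\rho/4)$.
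\end{proof}

\subsection{A partition of unity}\label{Sec:Partition}
Given $R$, take $D=C_2R$. Here $C_2\ge2$ is chosen, using Lemma \ref{Lem:depth}, so that all closed geodesics of length at most $R+1$ are $D$--thick. Let $x_i$ be the $R^{O(1)}$ points of Proposition \ref{Prop:cover}. Write $\nu_i=\nu(x_i)$ and $\sv_i=\sv(x_i)$. Fix a smooth $\omega\ge0$ supported in $(-\rho/10,\rho/10)$ with $\int\omega=1$.

\begin{lemma}\label{Lem:partition}
There are smooth functions $\chi_i$ supported in $B(x_i,2\rho)$, with $0\le\chi_i\lesssim1/\nu_i$, such that
$$
\sum_i\sum_{\phi\in\Gamma}\chi_i(\phi x)=\omega(\sigma(x))\qquad\text{whenever }\sys(x)\ge e^{-D}.
$$
The derivatives of $\chi_i$ of order at most $L+1$, measured in $\|\cdot\|_{x_i}$, are at most $R^{O(1)}/\nu_i$.
\end{lemma}

\begin{proof}
Let $\chi_i^0\ge0$ be supported in $B(x_i,2\rho)$ and equal to $1$ on $B(x_i,\rho)$, with bounded derivatives. Put $f=\sum_i\nu_i^{-1}\sum_\phi\chi_i^0\circ\phi$. By (P4), the derivatives of $f$ are at most $R^{O(1)}$. If $\sys(x)\ge e^{-D}$ and $|\sigma(x)|\le\rho/10$, then a translate of $x$ lies in some $B(x_i,\rho/2)$. So at least $\nu(x)\asymp\nu_i$ translates lie in $B(x_i,\rho)$, and $f(x)\ge c$ for a constant $c>0$. Take $\chi_i=\nu_i^{-1}\chi_i^0\,\Theta(f)\,\omega(\sigma)$, where $\Theta\ge0$ is smooth on $[0,\infty)$ and $\Theta(s)=1/s$ for $s\ge c$.
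\end{proof}

Consequently, for any function $\Phi$ supported in $(0,R+1]$,
\begin{equation}\label{Eq:unfold}
\sum_\gamma\sum_{n\ge1}\ell(\gamma)\,\Phi(n\ell(\gamma))=\sum_i\sum_{\phi\in\Gamma}\Phi(\ell_\phi)\int_{\Ax(\phi)}\chi_i,
\qquad\text{and}\qquad\int_{\Ax(\phi)}\chi_i\lesssim\frac1{\nu_i}.
\end{equation}
Orbifold points cause no trouble here. Suppose a lift of $\gamma$ has pointwise stabilizer $F$. Then the integrals over all the lifts add up to $\ell(\gamma)/|F|$, and exactly $|F|$ elements translate each lift by $n\ell(\gamma)$. The identity also holds for each $\gamma$ separately.

\section{Geodesics in the thin part}

\begin{lemma}\label{Lem:Margulis}
There is a compact set $K_1\subset\cM$ with the following property. Let $x\in\cN_1$, $R\ge1$ and $0\le\theta\le1$, and fix $C_0$. Consider the $s\in[0,1]$ such that $\sys(g_Ru_sx)\le C_0\sys(u_sx)$ and the segment from $u_sx$ to $g_Ru_sx$ spends time at least $\theta R$ outside $K_1$. They form a set of measure $O(e^{-(\theta-\delta)R})$.
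\end{lemma}

\begin{proof}
Put $\delta_1=\delta/2$. We use the inequality of Eskin--Masur and Athreya \cite{EMa,At}, in its form for horocycle arcs; see also \cite[\S6]{AG}. There is $c_1\ge1$ such that, for every $\tau$, there are a constant $b$ and a function $\Upsilon$ on the moduli space, comparable to $\max(1,\sys^{-1-\delta_1})$, with
$$
\Upsilon(u_sy)\le c_1\Upsilon(y)\quad(|s|\le1),\qquad
\int_0^1\Upsilon(g_\tau u_sy)\,ds\le c_1e^{-(1-\delta_1)\tau}\Upsilon(y)+b.
$$
Choose $\tau$ so that $M=e^{2\tau}$ is an integer and $3c_1^2\le e^{\delta_1\tau}$. Consider the random walk $y_0=x$, $y_{j+1}=g_\tau u_{k_j/M}y_j$, where the $k_j\in\{0,\dots,M-1\}$ are independent and uniform.

Put $\Upsilon'=\Upsilon+b$. The conditional expectation of $\Upsilon'(y_{j+1})$ is always at most $3c_1^2\Upsilon'(y_j)$. It is at most $3c_1^2e^{-(1-\delta_1)\tau}\Upsilon'(y_j)$ when $y_j$ is outside some compact set $K_0$. Let $n=\lfloor R/\tau\rfloor$, and let $n'$ be the number of $j<n$ with $y_j\notin K_0$. By induction,
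$$
\mathbb E\big[\Upsilon'(y_n)\,e^{(1-\delta_1)\tau n'}\big]\le e^{\delta_1R}\,\Upsilon'(x).
$$

If the $k_j$ are the digits of $s$ in base $M$, then $g_{j\tau}u_sx=u_{s'}y_j$ for some $s'\in[0,1]$. Let $K_1$ be the union of the sets $g_tu_{s'}K_0$ for $0\le t\le\tau$ and $0\le s'\le1$. For $s$ as in the statement, $\tau n'\ge\theta R-\tau$ and $\Upsilon'(y_n)\gtrsim\Upsilon'(x)$. Markov's inequality finishes the proof.
\end{proof}

Fix $x_0\in\cN_1$ and $R\ge1$. We call $\phi\in\Gamma$ a \emph{return} to $x_0$ if
\begin{equation}\label{Eq:return}
\phi y=e^\sigma g_tx\qquad\text{for some }x,y\in B(x_0,3\rho),\ |t-R|\le\rho,\ \sigma\in\R.
\end{equation}
By (P2), this forces $\sigma=O(\rho)$. We call the orbit segment from $x$ to $g_tx$, rescaled to area one, a \emph{segment of $\phi$}.

\begin{proposition}\label{Prop:returns}
There is a compact set $K\subset\cM$ such that, for all $x_0$, $R$ and $0\le\theta\le1$, the number of returns with a segment spending time at least $\theta R$ outside $K$ is $O(\nu(x_0)e^{(h-\theta+\delta)R})$.
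\end{proposition}

\begin{proof}
For each such $\phi$, choose $x$ as in \eqref{Eq:return} and put
$$
\mathcal B_\phi=\{x+v+iw:\ v,w\in V,\ \|e^Rv\|_{g_Rx}\le\rho,\ \|w\|_x\le\rho\}.
$$
By (P3) and unique lifting, $g_s\mathcal B_\phi\subset B(g_sx,3\rho)$ for $0\le s\le R$. In particular, $\mathcal B_\phi$ and $\phi^{-1}g_R\mathcal B_\phi$ lie in $B(x_0,C\rho)$. Since $\phi$ preserves Lebesgue measure on $V$, we have $\vol\mathcal B_\phi\asymp e^{-hR}\sv(x_0)$. By (P4), each point lies in $O(\nu(x_0))$ of these sets.

Let $\mathcal E$ be their union. Take $K$ large compared to $K_1$. By (P1), each $x'\in\mathcal E$ has $\sys(g_Rx')\asymp\sys(x')$, and its orbit spends time at least $\theta R-1$ outside $K_1$ before time $R$. By Lemma \ref{Lem:Margulis},
$$
\rho\vol\mathcal E=\int_{B(x_0,1/10)}\big|\{s\in[0,\rho]:u_sx\in\mathcal E\}\big|\,dx\lesssim\sv(x_0)\,e^{-(\theta-\delta)R}.
$$
Comparing volumes gives the bound.
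\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:thin}]
Apply \eqref{Eq:unfold} to the closed geodesics in question whose length is within $\rho$ of $R$. Every $\phi$ that contributes for the index $i$ is a return to $x_i$, and one of its segments is a full period. So their number is at most $R^{O(1)}e^{(h-\theta+\delta)R}$. Sum over the length intervals, and start with a smaller $\delta$.
\end{proof}

\section{The Hodge bundle and marked points}\label{Sec:Hodge}

Let $1\le d\le4r$. On $H^1(S;\C)^{\otimes d}$ we use the bilinear pairing $\langle\cdot,\cdot\rangle$ induced by the intersection form, and the Hodge norm. A \emph{section} is a smooth $\Gamma$--equivariant map from $\cN_1$ to this space, with compact support modulo $\Gamma$. For two sections put
$$
\cC_t(F,F')=e^{-dt}\int_\cM\langle F(x),F'(g_tx)\rangle\,d\mu(x).
$$
Let $Y$, $U_+$ and $U_-$ be the generators of $g_t$ and of the upper and lower horocycle flows. With $\|\cdot\|$ the $L^2$ norm, put
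$$
\|F\|_\xi=\|F\|+\jx^{-1}\|YF\|+\jx^{-1/2}\big(\|U_+F\|+\|U_-F\|\big).
$$
Note that $\|F\|_{\xi'}\le\langle\xi-\xi'\rangle\|F\|_\xi$. Write $z_j=s_j-h\in(-1,0]$.

\begin{proposition}\label{Prop:corr}
There are bilinear forms $\Pi_j$ of finite rank on sections, with $|\Pi_j(F,F')|\le C_j\|F\|_0\|F'\|_0$, such that the following holds. Let $\varphi$ be smooth and supported in $[-1,1]$, let $R\ge2$ and $\xi\in\R$, and put $\Psi(t)=\varphi(t-R)e^{-i\xi t}$. Then
$$
\int\Psi(t)\,\cC_t(F,F')\,dt=\sum_{z_j>-1+\delta}\Pi_j(F,F')\int\Psi(t)e^{z_jt}dt+O\big(e^{-(1-\delta)R}\|F\|_\xi\|F'\|_\xi\big).
$$
Moreover,
\begin{equation}\label{Eq:Pi0}
\Pi_0(F,F')=(-1)^d\int_\cM\langle a_x^{\otimes d},F\rangle\,d\mu\int_\cM\langle F',b_x^{\otimes d}\rangle\,d\mu.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: marked points.}
On a surface $x\in\cN_1$ with flat coordinates $(\mathrm x,\mathrm y)$, write the harmonic representative of a class $c$ as $P_c\,d\mathrm x+Q_c\,d\mathrm y$. The Hodge norm of $c$ is the $L^2$ norm of $(P_c,Q_c)$. Write the harmonic representative of $c'$ on $g_tx$ in the same way, and pull it back by the affine map $g_t$ from $x$ to $g_tx$. This gives
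$$
\langle c,c'\rangle=\int_x\big(e^{-t}P_c\cdot Q_{c'}\circ g_t-e^{t}Q_c\cdot P_{c'}\circ g_t\big)\,d\mathrm x\,d\mathrm y.
$$
Extend $P$ and $Q$ to tensors by $Q_{c_1\otimes\dots\otimes c_d}(p_1,\dots,p_d)=\prod Q_{c_j}(p_j)$, and likewise for $P$. Sections $F$ and $F'$ then give functions $Q_F$ and $P_{F'}$ on $\cM^{(d)}$. Multiplying out and using the Cauchy--Schwarz inequality, we get for $t\ge0$
\begin{equation}\label{Eq:marked}
\cC_t(F,F')=(-1)^d\int_{\cM^{(d)}}Q_F\cdot P_{F'}\circ g_t+O\big(e^{-2t}\|F\|\|F'\|\big).
\end{equation}
The measure on $\cM^{(d)}$ is $\mu$ times Lebesgue measure on the fibers, and it is $\SL$--invariant.

For $g\in\SL$, pull the harmonic representative of $c$ on $gx$ back to $x$. The result minimizes a constant-coefficient $L^2$ norm, depending smoothly on $g$, over the closed $L^2$ forms in the class $c$. So it is a smooth function of $g$ with values in $L^2$. Its derivatives at the identity are bounded by a universal multiple of the Hodge norm of $c$. Hence $Q_F$ and $P_{F'}$ are smooth vectors in $L^2(\cM^{(d)})$, and
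$$
\|Q_F\|_\xi\lesssim\|F\|_\xi,\qquad\|P_{F'}\|_\xi\lesssim\|F'\|_\xi.
$$

\emph{Step 2: the resolvent.}
Let $\pi(g)f=f\circ g^{-1}$ on $L^2(\cM^{(d)})$, and let $Y,U_\pm$ now act through $\pi$. The Casimir operator $\Omega=Y^2+2Y+4U_-U_+$ is self-adjoint and commutes with $\pi$. Up to a null set, $\cM^{(d)}$ is an affine invariant submanifold of a stratum with $d$ more marked points. The theorem of Avila and Gou\"ezel \cite[Theorem 2.3, Remark 2.4]{AG} says that complementary series with parameter bounded away from $0$ occur in it only finitely often, counting multiplicity.

Now $\Omega\le-1$ on the principal series, $\Omega\in\{-1,0,3,\dots\}$ on the discrete series and their limits, and $\Omega=u^2-1$ on the complementary series with parameter $u$. Also $L^2(\cM^{(d)})\subset L^2(\cM^{(4r)})$. So the spectrum of $\Omega$ in $(-1,3)$ is contained in the discrete set of numbers $z_j(z_j+2)$.

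For $\RE z>0$ put $\cR(z)=\int_0^\infty e^{-zt}\pi(g_t)\,dt=(z-Y)^{-1}$. We have
$$
\cR(z)U_-=U_-\cR(z+2),\qquad \Omega-z(z+2)=(Y-z)(Y+z+2)+4U_-U_+.
$$
Therefore, on smooth vectors,
\begin{equation}\label{Eq:Casimir}
\cR(z)=\big(\Omega-z(z+2)\big)^{-1}\big(4U_-\cR(z+2)U_+-(Y+z+2)\big).
\end{equation}
In the strip $-1<\RE z\le1/2$ we have $\|\cR(z+2)\|\le1$ and $\IM z(z+2)=2(\RE z+1)\IM z$. Pair \eqref{Eq:Casimir} with a smooth vector $f'$ and move $U_-$ onto $f'$. We find that $(\cR(z)f,f')$ is meromorphic in the strip, with at most simple poles at the $z_j$. For $\RE z\ge-1+\delta$, at a fixed distance from the poles, the first factor in \eqref{Eq:Casimir} has norm $O(1/\langle\IM z\rangle)$. Hence
\begin{equation}\label{Eq:resolvent}
|(\cR(z)f,f')|\lesssim\|f\|_{\IM z}\|f'\|_{\IM z}.
\end{equation}

By the mean ergodic theorem, the residue at $0$ is $\int f\int\overline{f'}$. For $j\ge1$, the residue at $z_j$ depends only on the projection of $f$ to a finite sum of irreducible representations. It vanishes when $f$ is in the image of $U_-$, because $\cR(z+2)$ is holomorphic at $z_j$. The $\mathrm{SO}(2)$--finite vectors of an irreducible representation are dense among its smooth vectors, and they are finite-dimensional modulo $U_-$. So the residue has finite rank.

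\emph{Step 3: conclusion.}
By \eqref{Eq:marked}, the Laplace transform $\widehat\cC(z)$ of $\cC_t(F,F')$ differs from $(-1)^d(\cR(z)Q_F,\overline{P_{F'}})$ by a function that is holomorphic and $O(\|F\|\|F'\|)$ in $\RE z>-1$. Let $\Pi_j(F,F')$ be its residue at $z_j$. Since $\int_xQ_c=\langle a_x,c\rangle$ and $\int_xP_c=\langle c,b_x\rangle$, we get \eqref{Eq:Pi0}. Finally,
$$
\int\Psi\,\cC_t\,dt=\frac1{2\pi i}\int_{\RE z=1/2}\Big(\int\Psi(t)e^{zt}dt\Big)\widehat\cC(z)\,dz,
$$
and the inner integral is $O(e^{R\RE z}\langle\IM z-\xi\rangle^{-4})$. Move the contour to $\RE z=-1+\delta$ and use \eqref{Eq:resolvent}.
\end{proof}

For $1\le k,l\le2r$, regard $E_{k,l}=\bigwedge^kH_\C\otimes\bigwedge^lH_\C$ as a subspace of $H^1(S;\C)^{\otimes d}$, with $d=k+l$. Let $n_j(k,l)$ be the rank of $\Pi_j$ when its first argument is restricted to sections with values in $E_{k,l}$. Define
\begin{equation}\label{Eq:mj}
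m_j=\sum_{k,l=1}^{2r}(-1)^{k+l}\,kl\,n_j(k,l).
\end{equation}
The symmetric tensor $a_x^{\otimes d}$ pairs trivially with $E_{k,l}$ unless $k=l=1$. So \eqref{Eq:Pi0} gives $m_0=1$.

\section{Main counting statement}

\begin{theorem}\label{Thm:trace}
Let $\varphi_1$ be smooth and supported in $(-\rho/3,\rho/3)$, and let $\varphi=\varphi_1*\varphi_1*\varphi_1$. Put $\Psi(t)=\varphi(t-R)e^{-i\xi t}$. For large $R$ and all $\xi\in\R$,
$$
\sum_\gamma\sum_{n\ge1}\ell(\gamma)e^{-hn\ell(\gamma)}\Psi(n\ell(\gamma))
=\sum_{z_j>-1+\delta}m_j\int\Psi(t)e^{z_jt}dt+O\big(\jx^{2r-1}e^{-(1-3\delta)R}\big).
$$
\end{theorem}

We define a quantity $\cI$ and show that it equals each side, up to the stated error.

\subsection{Wave packets}
Put
$$
\ep_1=e^{-\eta R},\qquad\ep=\ep_1\jx^{-1/2},\qquad\Lambda=\ep^{2-4r}\ep_1^{4r-2h}=\jx^{2r-1}\ep_1^{2-2h}.
$$
Fix an index $i$ as in \S\ref{Sec:Partition}. We identify $B(x_i,1/10)$ with its image under the period map, measure vectors with $\|\cdot\|_{x_i}$, and write $a_i+ib_i$ for the periods of $x_i$.

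Choose a basis of $V$ that is orthonormal for a Euclidean norm comparable to $\|\cdot\|_{x_i}$, and whose last $h-2r$ vectors span $V_{\rm rel}$. This gives $2h$ real coordinates on $V_\C$. Call \emph{absolute} the $4r$ coordinates that vanish on $V_{\rm rel}\otimes\C$. Let $\cQ\subset V_\C$ be the box where the absolute coordinates are at most $\ep$ in size and the others are at most $\ep_1$. Then $\vol\cQ\asymp\sv_i\ep^2/\Lambda$.

Fix a smooth function supported in $(-1,1)$, with integral one, whose moments of orders $1,\dots,L$ vanish. Let $J$ be the product of rescaled copies of it, supported in $\cQ$ and normalized by $\int J=1$. Taylor's formula gives the following.

\smallskip\noindent\textbf{(T)}
Let $\mathcal G$ be a function on $\cQ\times\cQ$. Suppose that, after rescaling $\cQ$ to the unit cube, its derivatives of order $L+1$ are at most $M$. Then $\iint J(w)J(w')\mathcal G(w,w')\,dw\,dw'=\mathcal G(0,0)+O(M)$.

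\smallskip
For $q\in B(x_i,2\rho)$, define a real linear form on $V_\C$ and two functions supported in $q+\cQ$ by
\begin{gather*}
\vartheta_q(v+iv')=\frac{\langle v,b_q\rangle-\langle a_q,v'\rangle}{2\area(q)},\\
f_q(x)=J(x-q)e^{-i\xi\vartheta_q(x-q)},\qquad f'_q(x)=J(x-q)e^{i\xi\vartheta_q(x-q)}.
\end{gather*}
Fix $k$ and $l$. Let $\se$ run over a basis of $E_{k,l}$ that is orthonormal for the Hodge norm at $x_i$. Let $\se^*\in H^1(S;\C)^{\otimes d}$ be the Hodge duals, so that $\sum_\se\langle c,\se^*\rangle\se=c$ for $c\in E_{k,l}$. Define sections
$$
F_{q,\se}(x)=\sum_{\phi\in\Gamma}\phi\se\int f_q(e^\sigma\phi^{-1}x)e^{h\sigma}d\sigma,\qquad
F'_{q,\se}(x)=\sum_{\phi\in\Gamma}\phi\se^*\int f'_q(e^\sigma\phi^{-1}x)e^{h\sigma}d\sigma.
$$
We abbreviate these to $F$ and $F'$, and write $\bS[\,\cdot\,]=\sum_i\sum_\se\int\chi_i(q)[\,\cdot\,]\,dq$. Put
$$
\cI_{k,l}=\bS\Big[\int\Psi(t)\,\cC_t(F,F')\,dt\Big],\qquad\cI=\sum_{k,l}(-1)^{k+l}kl\,\cI_{k,l}.
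$$

\subsection{The geometric side}\label{Sec:Geometric}

\begin{lemma}\label{Lem:geometric}
The left side of Theorem \ref{Thm:trace} equals $\cI+O(\jx^{2r-1}e^{-(1-3\delta)R})$.
\end{lemma}

\begin{proof}
For $\phi\in\Gamma$, let $A$ be the action of $\phi^{-1}$ on $V$, and put
$$
\Delta_\phi(t)=\sum_{k=1}^{2r}(-1)^{k+1}k\,e^{-kt}\tr\big(A|\textstyle\bigwedge^kH\big).
$$
Unfold, using $dx=e^{2h\sigma}d\sigma\,d\mu$ and $\sum_\se\langle\se,\phi\se^*\rangle=\tr(A|E_{k,l})$. We get $\cI=\sum_i\sum_\phi\cI(i,\phi)$, where
$$
\cI(i,\phi)=\int\chi_i(q)\Psi(t)\Delta_\phi(t)^2f_q(x)f'_q(y)\,e^{h\sigma}\,dq\,dx\,d\sigma\,dt,\qquad y=\phi^{-1}e^\sigma g_tx.
$$
In periods, $a_y=e^{\sigma+t}Aa_x$ and $b_y=e^{\sigma-t}Ab_x$. By \eqref{Eq:unfold}, we must compare $\cI(i,\phi)$ with
$$
\cI_0(i,\phi)=e^{-h\ell_\phi}\Psi(\ell_\phi)\int_{\Ax(\phi)}\chi_i.
$$
Both vanish unless $\phi$ is a return to $x_i$. For a return, (P3) gives $\|e^{-R}A\|\lesssim1$, so $\Delta_\phi$ and its derivatives are bounded near $R$. Call a return \emph{good} if one of its segments spends time at least $T$ over $K$, and \emph{bad} otherwise.

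\emph{Step 1: bad returns.}
By Proposition \ref{Prop:returns} there are $O(\nu_ie^{(h-1+\delta)R})$ bad returns. For each of them, $\cI_0(i,\phi)\lesssim e^{-hR}/\nu_i$.

In $\cI(i,\phi)$, the integral over $q$ is $O(1/(\nu_i\vol\cQ))$, and it vanishes unless $y-x\in2\cQ$. For fixed $x$, this condition determines $\langle a_y,b_i\rangle$ and $\langle a_i,b_y\rangle$ up to $O(\ep)$, and both are close to $1$. So it confines $(\sigma,t)$ to a set of measure $O(\ep^2)$. Also, $a_x$ lies in the image of a bounded ball under $e^{-R}A^{-1}$, which confines $x$ to a set of volume $O(e^{-hR}\sv_i)$. Hence $\cI(i,\phi)\lesssim\Lambda e^{-hR}/\nu_i$. In total, the bad returns contribute at most $R^{O(1)}\Lambda e^{-(1-\delta)R}$, which is within the error.

\emph{Step 2: closing a good return.}
Let $x,y,\sigma,t$ satisfy \eqref{Eq:return} with a segment spending time at least $T$ over $K$. By Lemma \ref{Lem:hyp} and (P2), for all $v\in V$,
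\begin{equation}\label{Eq:rankone}
e^{-t}Av=\langle a_i,v\rangle b_i+O(\rho)\|v\|,\qquad e^{-t}A^{-1}v=\langle v,b_i\rangle a_i+O(\rho)\|v\|.
\end{equation}
So both maps are small perturbations of rank one projections. Therefore $A$ has an eigenvector $b_*=b_i+O(\rho)$ and $A^{-1}$ has an eigenvector $a_*=a_i+O(\rho)$, with eigenvalues $e^{R+O(\rho)}$. Normalize them by $\langle a_*,b_*\rangle=1$. Since $A$ preserves the pairing, the two eigenvalues are equal, say to $e^\ell$.

Let $x_*$ be the point of the chart with periods $a_*+ib_*$. Move $(a_y,b_x,\sigma,t)$ linearly to $(a_*,b_*,0,\ell)$. By \eqref{Eq:rankone}, the corresponding $a_x$ and $b_y$ stay within $O(\rho)$ of $a_i$ and $b_i$. By unique lifting, $\phi x_*=g_\ell x_*$. So $\ell=\ell_\phi$, and the part of $\Ax(\phi)$ in the chart consists of the points $\alpha a_*+i\beta b_*$ with $\alpha,\beta>0$.

The hyperplanes $W_+=\{v:\langle v,b_*\rangle=0\}$ and $W_-=\{v:\langle a_*,v\rangle=0\}$ are $A$--invariant. By \eqref{Eq:rankone}, the maps
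$$
M_+=e^{-\ell}A^{-1}|_{W_+},\qquad M_-=e^{-\ell}A|_{W_-}
$$
have norm $O(\rho)$. Also $|\det M_+|=e^{-h\ell}$.

Now $\Delta_\phi(\ell)$ is minus the derivative of $\det(I-ze^{-\ell}A|H)$ at $z=1$. So it is the product of the numbers $1-e^{-\ell}\lambda$ over the eigenvalues $\lambda\ne e^\ell$ of $A|H$. The maps $A$ and $A^{-1}$ have the same eigenvalues on $H$, and their eigenvalues on $V_{\rm rel}$ are roots of unity. Hence
\begin{equation}\label{Eq:det}
\det(I-M_\pm)=\Delta_\phi(\ell)\big(1+O(e^{-R})\big).
\end{equation}

\emph{Step 3: the contribution of a good return.}
Put $w=x-q$ and $w'=y-q$. Decompose
$$
q=(\alpha a_*+\tilde a)+i(\beta b_*+\tilde b),\qquad w=(w_1a_*+w_+)+i(w_2b_*+w_-),
$$
with $\tilde a,w_+\in W_+$ and $\tilde b,w_-\in W_-$, and decompose $w'$ in the same way. Put $t_1=\sigma+t-\ell$ and $t_2=\sigma-t+\ell$. The relation between the periods of $x$ and $y$ becomes
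\begin{align*}
e^{t_1}&=\frac{\alpha+w_1'}{\alpha+w_1},&\tilde a&=(I-e^{-t_1}M_+)^{-1}(e^{-t_1}M_+w_+'-w_+),\\
e^{t_2}&=\frac{\beta+w_2'}{\beta+w_2},&\tilde b&=(I-e^{t_2}M_-)^{-1}(e^{t_2}M_-w_--w_-').
\end{align*}
Conversely, for $\alpha,\beta=1+O(\rho)$ and $w,w'\in\cQ$, these formulas define points with $\phi y=e^\sigma g_tx$, by unique lifting. So we may use $(\alpha,\beta,w,w')$ as variables of integration. For fixed $(\alpha,\beta,w)$, the map $(t_1,\tilde a,t_2,\tilde b)\mapsto w'$ has block triangular derivative, and we find
$$
dq\,dx\,d\sigma\,dt=\frac{e^{-h\ell-(h-1)t_1}\;d\alpha\,d\beta\,dw\,dw'}{2(\alpha+w_1')(\beta+w_2')\det(I-e^{-t_1}M_+)\det(I-e^{t_2}M_-)}.
$$

The oscillating factor in the integrand is $e^{-i\xi\ell}e^{i\xi\Xi}$, where
$$
\Xi=\vartheta_q(w'-w)-\tfrac12(t_1-t_2).
$$
Since $M_\pm$ preserve $V_{\rm rel}$, the function $\Xi$ depends on $(w,w')$ only through the absolute coordinates. To first order in $(w,w')$, both of its terms equal $\frac{w_1'-w_1}{2\alpha}-\frac{w_2'-w_2}{2\beta}$. So $\Xi$ vanishes to second order. After rescaling $\cQ$ to the unit cube, the derivatives of $\xi\Xi$ of order $j\ge1$ are therefore $O(|\xi|\ep^{\max(j,2)})=O(\ep_1^j)$.

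Apart from $J(w)J(w')$, the remaining factors have derivatives at most $R^{O(1)}e^{-hR}/\nu_i$ before rescaling. So (T) applies with $M=R^{O(1)}\ep_1^{L+1}e^{-hR}/\nu_i$. At $w=w'=0$ we have $t=\ell$, $\sigma=0$ and $q=\alpha a_*+i\beta b_*$. Moreover $d\alpha\,d\beta/(2\alpha\beta)$ is the measure on $\Ax(\phi)$. Using \eqref{Eq:det}, we obtain
$$
\cI(i,\phi)=\frac{\Delta_\phi(\ell)^2\,\cI_0(i,\phi)}{\det(I-M_+)\det(I-M_-)}+O(M)=\cI_0(i,\phi)+O\big(e^{-(h+1)R}/\nu_i\big).
$$
By Proposition \ref{Prop:returns} with $\theta=0$, there are $O(\nu_ie^{(h+\delta)R})$ returns. Summing over $\phi$ and $i$ finishes the proof.
\end{proof}

\subsection{The spectral side}
By \eqref{Eq:mj}, Theorem \ref{Thm:trace} follows from Lemma \ref{Lem:geometric} and the next lemma.

\begin{lemma}\label{Lem:spectral}
For each $k$ and $l$,
$$
\cI_{k,l}=\sum_{z_j>-1+\delta}n_j(k,l)\int\Psi(t)e^{z_jt}dt+O\big(\jx^{2r-1}e^{-(1-3\delta)R}\big).
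$$
\end{lemma}

\begin{proof}
On $q+\cQ$, the form $\vartheta_q$ is $O(1)$ on the vector field $Y$ and $O(\ep)$ on the vector fields $U_\pm$. For example, $U_+$ is the vector $b_x$, and $\langle b_x,b_q\rangle=\langle b_x-b_q,b_q\rangle=O(\ep)$. Since $|\xi|\ep\le\ep^{-1}$, we get
\begin{equation}\label{Eq:packets}
|f_q|\lesssim\frac1{\vol\cQ},\qquad|Yf_q|\lesssim\frac{\ep^{-1}+|\xi|}{\vol\cQ},\qquad|U_\pm f_q|\lesssim\frac{\ep^{-1}}{\vol\cQ},
\end{equation}
and the same bounds hold for $f_q'$. By (P4), summing over $\Gamma$ multiplies a squared $L^2$ norm by $O(\nu_i)$. Also $\int\chi_i\lesssim\sv_i/\nu_i$.

\emph{Case 1: $|\xi|\ge e^{\eta R}$.}
Put
$$
\widetilde F=\int\varphi_1(\tau)e^{-(d+i\xi)\tau}F\circ g_{-\tau}\,d\tau,\qquad
\widetilde F'=\int\varphi_1(\tau)e^{-(d+i\xi)\tau}F'\circ g_{\tau}\,d\tau.
$$
Then
$$
\int\Psi(t)\,\cC_t(F,F')\,dt=\int\varphi_1(t-R)e^{-i\xi t}\,\cC_t(\widetilde F,\widetilde F')\,dt.
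$$
For each $x$, the set of $(\sigma,\tau)$ with $e^\sigma g_\tau x\in q+\cQ$ has measure $O(\ep^2)$. So the Cauchy--Schwarz inequality and \eqref{Eq:packets} give
$$
\|\widetilde F\|_\xi^2,\ \|\widetilde F'\|_\xi^2\lesssim\nu_i\,\ep_1^{-2}\,\frac{\ep^2}{\vol\cQ}\asymp\frac{\nu_i}{\sv_i}\,\ep_1^{-2}\Lambda.
$$
Therefore $\bS[\|\widetilde F\|_\xi\|\widetilde F'\|_\xi]\lesssim\jx^{2r-1}e^{\delta R}$.

Apply Proposition \ref{Prop:corr} to $\widetilde F$ and $\widetilde F'$. Its error term is acceptable. So are its main terms, because $\Pi_j(\widetilde F,\widetilde F')\lesssim\jx^2\|\widetilde F\|_\xi\|\widetilde F'\|_\xi$ and
$$
\int\varphi_1(t-R)e^{(z_j-i\xi)t}dt\lesssim\jx^{-2-1/\eta}\le\jx^{-2}e^{-R}.
$$
The main terms in the statement of the lemma are $O(e^{-R})$ for the same reason.

\emph{Case 2: $|\xi|\le e^{\eta R}$.}
Now $\ep\gtrsim\ep_1^{3/2}$. So \eqref{Eq:packets} gives $\|F\|_0^2,\|F'\|_0^2\lesssim\nu_i\sv_i^{-1}\ep_1^{-3h-3}$, and hence
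\begin{equation}\label{Eq:lowfreq}
\bS\big[\|F\|_0\|F'\|_0\big]\lesssim e^{\delta R}.
\end{equation}
By Proposition \ref{Prop:corr}, it is enough to prove that for each $z_j>-1+\delta$,
\begin{equation}\label{Eq:rank}
\bS[\Pi_j(F,F')]=n_j(k,l)+O\big(e^{-(1+z_j-2\delta)R}\big).
\end{equation}

\emph{Claim.}
Let $G$ and $G'$ be fixed sections, with $G$ taking values in $E_{k,l}$. For $0\le t,t'\le R+1$,
\begin{equation}\label{Eq:reproduce}
\bS\big[\cC_t(G,F')\,\cC_{t'}(F,G')\big]=\cC_{t+t'}(G,G')+O(e^{-2R}).
\end{equation}

To prove this, put $G_t=e^{-dt}G\circ g_{-t}$ and $G'_{t'}=e^{-dt'}G'\circ g_{t'}$. Extend both to $\cN$, homogeneously of degree $-h$. Unfolding and summing over $\se$, we see that the left side of \eqref{Eq:reproduce} is
$$
\sum_i\int\chi_i(q)J(w)J(w')\,e^{i\xi\vartheta_q(w'-w)}\big\langle G_t(q+w'),G'_{t'}(q+w)\big\rangle\,dq\,dw\,dw'.
$$
Hodge norms on $H^1(S)$ change by a factor at most $e^t$ in time $t$. Together with (P3), this shows that $G_t$ is bounded, with bounded derivatives in the real directions $V$. Likewise $G'_{t'}$ is bounded, with bounded derivatives in the imaginary directions $iV$.

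Substitute $q=q'-\RE w-i\IM w'$. The arguments of $G_t$ and $G'_{t'}$ become $q'+\RE(w'-w)$ and $q'+i\IM(w-w')$. So their pairing has bounded derivatives in $(w,w')$. Since $|\xi|\ep\lesssim\ep_1^{1/2}$, we may apply (T) with $M=R^{O(1)}\ep_1^{(L+1)/2}/\nu_i$. As $\sv_i\lesssim\nu_i$, the total error is $O(e^{-2R})$. The main term is $\sum_i\int\chi_i\langle G_t,G'_{t'}\rangle$. For large $R$, the support of $G_t$ lies in $\{\sys\ge e^{-D}\}$. So by Lemma \ref{Lem:partition} the main term is $\int_\cM\langle G_t,G'_{t'}\rangle\,d\mu=\cC_{t+t'}(G,G')$. This proves the claim.

Choose a smooth $\varphi_2$ supported in $[-\frac12,\frac12]$ such that $\int\varphi_2(t)e^{z_{j'}t}dt$ is $1$ for $j'=j$ and $0$ for all other $z_{j'}>-1+\delta$. Integrate \eqref{Eq:reproduce} against $\varphi_2(t-R)\varphi_2(t'-R)$, and apply Proposition \ref{Prop:corr} with frequency $0$ to each of the three correlations. Using \eqref{Eq:lowfreq} and dividing by $e^{2z_jR}$, we get
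$$
\bS\big[\Pi_j(G,F')\,\Pi_j(F,G')\big]=\Pi_j(G,G')+O\big(e^{-(1+z_j-2\delta)R}\big).
$$
Finally, choose once and for all sections $G_\alpha,G'_\alpha$, for $1\le\alpha\le n_j(k,l)$, that are dual bases for the restriction of $\Pi_j$. Then
$$
\Pi_j(G_\alpha,G_\alpha')=1,\qquad\Pi_j(F,F')=\sum_\alpha\Pi_j(G_\alpha,F')\,\Pi_j(F,G'_\alpha).
$$
Summing the previous estimate over $\alpha$ gives \eqref{Eq:rank}.
\end{proof}

\section{Proofs of Theorems \ref{Thm:main}, \ref{Thm:zeta} and \ref{Thm:smooth}}

Put
$$
Z(s)=-\zeta'(s)/\zeta(s)=\sum_\gamma\sum_{n\ge1}\ell(\gamma)e^{-sn\ell(\gamma)}.
$$
By Theorem \ref{Thm:thin} with $\theta=0$, this series converges for $\RE s>h$. For the same reason, the terms with $n\ge2$ contribute $O(e^{(h/2+\delta)R})$ to each of the counts below. This is negligible, since $h/2\le h-1$.

\begin{proof}[Proof of Theorem \ref{Thm:zeta}]
Put $\rho_1=\rho/3$. Choose $\varphi_1$ supported in $(-\rho_1,\rho_1)$ with $\rho_1\sum_{R\in\rho_1\Z}\varphi_1(t-R)=1$. Then $\int\varphi_1=1$, and $\varphi=\varphi_1*\varphi_1*\varphi_1$ satisfies the same identity. For $|\RE s-h|\le1$, apply Theorem \ref{Thm:trace} to the function $\varphi_1(t)e^{(h-\RE s)t}$, with $\xi=\IM s$. It shows that the entire function
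$$
\sum_{\gamma,n}\ell(\gamma)\varphi(n\ell(\gamma)-R)e^{-sn\ell(\gamma)}-\sum_{s_j>h-1+\delta}m_j\int\varphi(t-R)e^{(s_j-s)t}dt
$$
is $O(\langle\IM s\rangle^{2r-1}e^{(h-1+3\delta-\RE s)R})$.

Multiply by $\rho_1$ and sum over the large $R\in\rho_1\Z$. The remaining $R$ involve only finitely many closed geodesics. We conclude that
$$
Z(s)-\sum_{s_j>h-1+\delta}\frac{m_j}{s-s_j}
$$
extends holomorphically to $\RE s>h-1+3\delta$, and is $O(\langle\IM s\rangle^{2r-1})$ in $\RE s\ge h-1+4\delta$. The residues $m_j$ are integers, so $\zeta$ itself is meromorphic, with the stated orders. Since $\delta$ is arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:smooth}]
Write $\widehat\varphi(s)=\int\varphi(t)e^{st}dt$. Then
$$
\sum_{\gamma,n}\ell(\gamma)\varphi(n\ell(\gamma)-R)=\frac1{2\pi i}\int_{\RE s=h+1}Z(s)\widehat\varphi(s)e^{sR}\,ds.
$$
By Theorem \ref{Thm:zeta}, we may move the contour to a line $\RE s=h-1+\delta'$ that avoids the poles, with $0<\delta'\le\delta$.
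\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Let $\psi(R)=\sum_{n\ell(\gamma)\le R}\ell(\gamma)$. Let $\varphi\ge0$ be smooth, even and supported in $[-1,1]$, with integral one. For $0<\varepsilon<1$ put $\varphi_\varepsilon(t)=\varepsilon^{-1}\varphi(t/\varepsilon)$. Moving the contour to $\RE s=h-1+\delta$ gives
\begin{align*}
\psi*\varphi_\varepsilon(R)&=\frac1{2\pi i}\int_{\RE s=h+1}Z(s)\widehat\varphi(\varepsilon s)e^{sR}\,\frac{ds}s\\
&=\sum_{s_j>h-1+\delta}m_j\widehat\varphi(\varepsilon s_j)\frac{e^{s_jR}}{s_j}+O\big(\varepsilon^{1-2r}e^{(h-1+\delta)R}\big).
\end{align*}
Since $\psi$ is non-decreasing, $\psi(R)$ lies between $\psi*\varphi_\varepsilon(R-\varepsilon)$ and $\psi*\varphi_\varepsilon(R+\varepsilon)$. Hence
$$
\psi(R)=\sum_{s_j>h-1+\delta}m_j\frac{e^{s_jR}}{s_j}+O\big(\varepsilon e^{hR}+\varepsilon^{1-2r}e^{(h-1+\delta)R}\big).
$$
Taking $\varepsilon=e^{-R/(2r)}$ makes the error $O(e^{(h-\frac1{2r}+\delta)R})$. Discard the terms with $n\ge2$, and remove the weights $\ell(\gamma)$ by partial summation. This turns $e^{s_jR}/s_j$ into $\Li(e^{s_jR})+O(1)$ and proves the theorem.
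\end{proof}

\end{document}
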